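\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\af}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\perf}{\mathrm{perf}}
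\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\RZ}{RZ}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Tropical rigidity of $p$-adic analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a smooth Berkovich space of dimension at least two over $\CC_p$, or over any complete algebraically closed extension of $\QQ_p$, is determined by its tropical charts and by its pluripotential theory. A homeomorphism between two such spaces that preserves plurisubharmonic functions, or tropical affine functions with real slopes, is an analytic isomorphism up to an isomorphism of the ground fields. Our main tool is a Lipschitz estimate that is special to mixed characteristic. As a consequence, we prove that every piecewise linear homeomorphism, and every homeomorphism of the associated adic spaces, is analytic. Finally, we exhibit a surface whose adic space has homeomorphism group $S_5\times\Gal(\overline{\QQ}_p/\QQ_p)$.
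\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In this paper, we ask how much of a $p$-adic analytic space is remembered by its tropicalizations. By a theorem of Payne~\cite{Payne}, the topological space underlying the Berkovich analytification of a quasi-projective variety is the inverse limit of its tropicalizations. These carry polyhedral structures, and much work has gone into comparing them with analytic geometry. For curves, Baker, Payne and Rabinoff~\cite{BPR} showed that finite subgraphs are represented isometrically by suitable tropicalizations.

Cueto, H\"abich and Werner~\cite{CHW} took up the comparison in higher dimension, where metrics give way to piecewise linear structures. They embedded the tropical Grassmannian of planes into the analytic one and matched the piecewise linear structures on the two sides. Their results were extended by Draisma and Postinghel~\cite{DP} and by Gubler, Rabinoff and Werner~\cite{GRW}. Piecewise linear structures on general skeleta are studied in~\cite{Ducros,DHLY}, and Macpherson~\cite{Mac} assembled the logarithms of all analytic functions into a universal skeleton. Tropical charts also underlie the pluripotential theory of Chambert-Loir and Ducros~\cite{CLD}.

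A faithful tropicalization in the sense of~\cite{CHW} recovers a polyhedral subset of the analytic space. One can ask whether all tropicalizations together are faithful in the strongest sense, that is, whether they recover the structure sheaf. For curves they do not, since they only see a metric graph. We show that for $p$-adic spaces of higher dimension they do, and that much less information is already enough.

Let $K$ and $L$ be complete algebraically closed non-Archimedean extensions of $\QQ_p$, with absolute values normalized by $-\log|p|=1$. Smooth spaces are Hausdorff and, following Berkovich, have no boundary. A real function is \emph{tropically affine} if it is locally a real linear combination of functions $\log|f|$ with $f$ invertible. It is \emph{piecewise linear} if it is a rational linear combination of such functions locally for the Grothendieck topology of strictly analytic domains. Plurisubharmonic and pluriharmonic functions are defined by pullback to curves, as in~\cite{GR}. Here is our main result.

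\begin{thm}\label{thm:main}
Let $X$ and $Y$ be connected smooth analytic spaces of dimension $n\geq2$ over $K$ and $L$, respectively. For a homeomorphism $\varphi\colon X\to Y$, the following are equivalent:
\begin{enumerate}[(i)]
\item $\varphi$ identifies the sheaves of plurisubharmonic functions;
\item $\varphi$ identifies the sheaves of pluriharmonic functions;
\item $\varphi$ identifies the sheaves of tropically affine functions;
\item $\varphi$ identifies the sheaves of piecewise linear functions;
\item $\varphi$ extends to a homeomorphism $X^{\ad}\to Y^{\ad}$ of Huber's adic spaces;
\item $\varphi$ is induced by an isometric isomorphism $\sigma\colon K\to L$ and an isomorphism $X\otimes_{K,\sigma}L\simeq Y$ of $L$-analytic spaces.
\end{enumerate}
The two isomorphisms in \emph{(vi)} are unique.
\end{thm}

The theorem is local. It needs neither properness nor algebraicity, and it applies to the open bidisc over $\CC_p$. No relation between $K$ and $L$ is assumed, and integral slopes need not be preserved. Every homeomorphism $X^{\ad}\to Y^{\ad}$ induces one of Berkovich spaces, so the bare topological space $X^{\ad}$ determines both $K$ and $X$. In particular, we obtain:

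\begin{corollary}\label{cor:galois}
Let $Z$ be a smooth, proper, geometrically connected variety over $\QQ_p$ of dimension at least two. Then
\[
\Homeo\bigl(Z_{\CC_p}^{\ad}\bigr)=\Aut(Z_{\CC_p})\rtimes\Gal(\overline{\QQ}_p/\QQ_p).
\]
\end{corollary}

The closest published results concern the Zariski topology. Koll\'ar, Lieblich, Olsson and Sawin~\cite{KLOS} proved that it determines a normal projective variety of dimension at least two over an uncountable field of characteristic zero. Castle and O'Gorman~\cite{CO} treated quasi-projective varieties over uncountable algebraically closed fields. Like the reconstruction of function fields by Bogomolov and Tschinkel~\cite{BT}, these theorems use global families of divisors. In our setting the main difficulty is to show that $\varphi$ preserves hypersurfaces at all. A priori the image of a line is only a limit of curves of growing degree. In characteristic $p$ this really happens (Example~\ref{ex:sharp}), so a proof has to detect that $p\neq0$.

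We do this through a Lipschitz estimate, which is the core of the paper. Conjugate the small translations of $Y$ by $\varphi$. By potential theory on curves, control of these maps on finitely many tubes in $X$ propagates to all tubes defined over an infinite tamely ramified ring (Proposition~\ref{pr:uniform}). This yields a concave modulus of continuity. On a range of scales where the modulus is almost linear, we build functions on $Y$ that imitate two coordinates $x_1,x_2$ of $X$. Comparing the two sides along the curve $x_2=x_1^p$, whose slope at $(1,1)$ is $p$, bounds the slope of the modulus from below by one (Proposition~\ref{pr:slope}). Once $\varphi$ is known to be bi-Lipschitz, an approximate form of von Staudt's construction produces the field isomorphism, and a theorem of Hartogs type produces the structure sheaf.

Section~\ref{sec:prelim} collects facts on harmonic functions and two criteria for analyticity. The Lipschitz estimate is proved in Section~\ref{sec:lipschitz}, and Section~\ref{sec:sheaf} deduces that each of (i)--(iii) implies (vi). Section~\ref{sec:pl} treats conditions (iv) and (v) and completes the proof of Theorem~\ref{thm:main}. In Section~\ref{sec:examples} we apply it to the varieties studied in~\cite{CHW} and show that its hypotheses cannot be dropped.

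\section{Analytic spaces and harmonic functions}\label{sec:prelim}

We write $\nu=-\log|\cdot|$, so that $\nu(p)=1$. Vectors carry the maximum norm. All affinoid and analytic domains are strict. A point is \emph{classical} if it is rational over the ground field. Classical points are dense in every analytic domain. Our general reference is~\cite{Berk}.

\subsection{Charts}
A \emph{chart} of a smooth space is an affinoid neighborhood $V$ of a point, together with \'etale coordinates $x_1,\dots,x_n$. The derivations $\partial/\partial x_i$ are bounded operators on $\cO(V)$. Hence Taylor's formula defines an action $(z,v)\mapsto z+v$ on $V$ of a small polydisc of vectors $v$, which lifts the translations of $\af^n$. For classical $z$, the map $v\mapsto z+v$ is an open immersion. If $z'=z+v$, we write $v=z'-z$. By compactness, two distinct classical points of $V$ with the same coordinates are uniformly separated by finitely many functions. So two classical points differ by a small translation as soon as all functions of norm at most one take sufficiently close values at them.

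\subsection{Logarithmic functions}
A \emph{planar curve} in a smooth space is the image of $\Omega\times\{0\}$ under an open immersion of $\Omega\times D$, where $\Omega$ is open in the analytic affine line and $D$ is an open polydisc. Affine lines and graphs in a polydisc are examples.

\begin{definition}
A continuous function $u$ with values in $(-\infty,\infty]$ is \emph{logarithmic} if its restriction to every planar curve is harmonic wherever it is finite. The points where $u=\infty$ are its \emph{poles}.
\end{definition}

For instance, $\nu(f)$ is logarithmic for every analytic function $f$. On an open disc, a logarithmic function $u\not\equiv\infty$ is superharmonic, being the increasing limit of the functions $\min(u,N)$. For a continuous superharmonic function $u$ on an open disc and a classical point $a$, put
\[
D(a,r)=\{\nu(T-a)\geq r\},\qquad \omega_a(r)=\min_{D(a,r)}u .
\]
We use the following facts from~\cite[Chapters 7 and 8]{BR} without further mention. The minimum is attained at the Gauss point of $D(a,r)$. The function $\omega_a$ is concave and nondecreasing. Its left derivative at $r$ is the \emph{mass} of $D(a,r)$ for a positive measure, the Laplacian of $u$. If $u$ is logarithmic, then its poles are classical, they carry this measure, and $u$ is constant on every disc without poles.

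\begin{lemma}\label{lm:min}
Let $u$ be logarithmic near a closed polydisc $B$ with radii in the value group. Then $u$ attains its minimum on $B$ at the Gauss point $\eta$. If $u(\eta)<c$, then $u<c$ on all residue classes of $B$ outside a proper Zariski closed subset. The same holds on the intersection of $B$ with a hyperplane $x_j=b$.
\end{lemma}

\begin{proof}
By compactness, every neighborhood of $\eta$ in $B$ contains the preimage of a nonempty Zariski open subset of the reduction. This gives the second claim. It also shows that every classical point lies on an affine line whose Gauss point is as close to $\eta$ as we like. The first claim follows from the case of a disc. The proof uses only affine lines, so it applies to hyperplanes as well.
\end{proof}

\begin{definition}
A homeomorphism $\theta$ between smooth spaces is \emph{harmonic} if $\nu(g)\circ\theta$ is logarithmic for every analytic function $g$ on an open subset of the target. A homeomorphism $\varphi\colon X\to Y$ with inverse $\chi$ is \emph{totally harmonic} if $\varphi$, $\chi$, $\chi\tau\varphi$ and $\varphi\tau'\chi$ are harmonic for all analytic isomorphisms $\tau$ between open subsets of $Y$ and $\tau'$ between open subsets of $X$.
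\end{definition}

Each of the conditions (i)--(v) of Theorem~\ref{thm:main} holds for analytic isomorphisms and is stable under restriction, inversion and composition. Each of (i)--(iii) implies that $\varphi$ is harmonic, and therefore that it is totally harmonic.

\subsection{Two criteria for analyticity}
The first criterion rests on Ax's estimate~\cite[Proposition~1]{Ax}. Let $\alpha$ be algebraic over a complete extension $H$ of $\QQ_p$, and assume that $\nu(\alpha-\alpha')\geq N$ for all its conjugates $\alpha'$. Then $\nu(\alpha-a)\geq N-p/(p-1)^2\geq N-2$ for some $a\in H$.

\begin{lemma}\label{lm:ax}
Let $U$ be a smooth space and $D$ the closed unit disc, with coordinate $\lambda$. Let $E\subset E'\subset U\times D$, with $E$ closed and $E'$ open. Assume that for every classical $y\in U$ the fiber $E_y$ is nonempty, and that any two classical points of $E'_y$ satisfy $\nu(\lambda-\lambda')\geq N$. Then every point of $U$ has a neighborhood $U'$ with an analytic function $h$ such that $\nu(\lambda-h)\geq N-3$ on $E\cap(U'\times D)$.
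\end{lemma}

\begin{proof}
The open subset $\{\nu(\lambda-\lambda')<N\}$ of $E'\times_UE'$ has no classical point, so it is empty. The image of $E$ in $U$ is closed, so it is all of $U$. Thus for any $y\in U$ the fiber $E'_y$ contains a point $\alpha$ that is algebraic over $\sH(y)$, and Ax's estimate applies to $\alpha$. By density, we may take $a=h(y)$ with $h$ analytic near $y$. Then $\nu(\lambda-h)\geq N-2$ on $E_y$, and we conclude by the properness of $E\to U$.
\end{proof}

A function $F$ on the classical points of a space is \emph{approximable} if, for every $N$, every point has a neighborhood carrying an analytic function $h$ with $\nu(F-h)\geq N$ at classical points.

\begin{lemma}\label{lm:hartogs}
Let $Y$ be smooth and let $F\colon Y(L)\to L$ be bounded near every point of $Y$. If the restriction of $F$ to every locally closed smooth curve is approximable, then $F$ is analytic.
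\end{lemma}

\begin{proof}
First let $Y$ be open in the affine line. On an affinoid domain $W\subset Y$, the sheaf of functions of norm less than a given bound has no first cohomology, by the Mittag-Leffler decomposition (see~\cite{vdP}). So the local approximations can be corrected to a global one. Hence $F$ is a uniform limit of elements of $\cO(W)$, and it is analytic.

Next, suppose that $F$ is bounded by $M$ on the closed unit polydisc and analytic in each variable separately. Write $F(a,t)=\sum c_m(a)t^m$ with $|c_m|\leq M$. The function $c_m$ is the uniform limit of $(F(a,t)-\sum_{j<m}c_j(a)t^j)/t^m$ as $t\to0$, so it is separately analytic by induction on $m$. By induction on the dimension, $F$ is given on the open unit polydisc by a power series with coefficients bounded by $M$.

In general, take a connected affinoid neighborhood $V$ of a given point, and a Noether normalization $\pi$ of $V$. Since $Y$ has no boundary, the point lies over a residue class $D$ of the closed unit polydisc. Choose $h_1,\dots,h_d\in\cO(V)$ and a nonzero function $\Delta$ on the polydisc such that, where $\Delta\neq0$, the map $\pi$ is \'etale and the $h_i$ form a basis of $\pi_*\cO_V$. For $a\in D(L)$ put
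\[
T_i(a)=\Delta(a)\sum_{\pi(y)=a}h_i(y)F(y).
\]
On a line contained in $\{\Delta=0\}$, the function $T_i$ vanishes. On any other line it is approximable away from the zeros of $\Delta$, because traces of analytic functions are analytic. As $T_i/\Delta$ is bounded, $T_i$ is analytic on the whole line. By the second step, $T_i$ is analytic on $D$. The trace form is invertible where $\Delta\ne0$, so $F$ agrees there with a bounded analytic function. This function extends to $\pi^{-1}(D)$ by normality. It equals $F$ everywhere, since $F$ is continuous along discs.
\end{proof}

\section{A Lipschitz estimate}\label{sec:lipschitz}

In this section and the next, $\varphi\colon X\to Y$ is a totally harmonic homeomorphism between smooth spaces of dimension $n\geq2$, and $\chi=\varphi^{-1}$. We do not yet know that $\varphi$ preserves classical points. We call a point $z$ \emph{good} if both $z$ and $\varphi(z)$ are classical.

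Fix a good point. Choose coordinates $x=(x_1,\dots,x_n)$ centered at it, such that $X$ contains the polydisc $\{\nu(x)>-3\}$ and $\varphi$ maps this polydisc into a polydisc of $Y$. Put $B=\{\nu(x)\geq0\}$ and $B^+=\{\nu(x)\geq-1\}$. For small $v\in L^n$ let
\[
\psi_v(z)=\chi(\varphi(z)+v).
\]
By compactness, there is an $s_*$ such that $\psi_v$ maps a neighborhood of $B^+$ into $\{\nu(x)>-2\}$ whenever $\nu(v)\geq s_*$. For a polynomial $f$, the function $\nu(f\circ\psi_v)$ is logarithmic. So is $v\mapsto\nu(f(\chi(y+v)))$ for classical $y\in\varphi(B)$.

\subsection{Uniform continuity}
Let $A_m\subset K$ be the ring of Witt vectors of the field with $p^{2^m}$ elements, and let $A_\infty=\bigcup_mA_m$. Fix a prime $\ell\neq p$ and a compatible system of roots of $p$, and put
\[
A=A_\infty[p^{1/\ell^k}:k\geq1].
\]
This is a valuation ring with infinite residue field and dense value group. It is not compact, so the next statement does not follow from continuity alone.

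\begin{prop}\label{pr:uniform}
Let $N_0\geq2$ be an integer and put $S(j,b)=B\cap\{\nu(x_j-b)\geq N_0+3\}$. There is an $s\geq s_*$ such that $\nu((x_j-b)\circ\psi_v)\geq N_0$ on $S(j,b)$, for all $j$, all $b\in A$ and all $v$ with $\nu(v)\geq s$.
\end{prop}

\begin{proof}
Put $N'=N_0+3$. Given $s$, call a subring $R\subset A$ \emph{$N$-stable} if $\nu((x_j-b)\circ\psi_v)\geq N$ on $S(j,b)$ for all $j$, all $b\in R$ and all $v$ with $\nu(v)\geq s$. We consider two kinds of extensions $R[\alpha]$, where $\alpha$ is a root of a monic polynomial $P\in R[T]$:
\begin{enumerate}[(a)]
\item $R=A_m$ with residue field $\FF_q$, and $P$ is quadratic with irreducible reduction. We put $\epsilon=2N'(N'+4)/q$ and $\mathfrak d=0$.
\item $R=A_\infty$ and $P=T^{\ell^k}-p$. We put $\epsilon=0$ and $\mathfrak d=1$.
\end{enumerate}
Assume that $3\leq N\leq N'$ and $\epsilon\leq1/3$. We claim that if $R$ is $N$-stable, then $R[\alpha]$ is $(N-3\epsilon-\mathfrak d)$-stable for the same $s$.

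We will use the following estimate. Let $u$ be logarithmic near $D(0,0)$. In case (a), assume also that $u$ is logarithmic near $D(0,-1/2)$ and that $u\geq-4$ there. Then, for $N_1\leq N'$,
\begin{equation}\label{eq:spread}
u\geq N_1\text{ on }D(a,N')\text{ for all }a\in R\quad\Longrightarrow\quad u\geq N_1-\epsilon\text{ on }D(0,0).
\end{equation}
Indeed, if $\omega_0(0)=N_1-\epsilon'$ with $\epsilon'>0$, then each residue class that meets $R$ has mass at least $\epsilon'/N'$. In case (b) this is impossible, as there are infinitely many such classes. In case (a) it gives $-4\leq\omega_0(-1/2)\leq N'-q\epsilon'/(2N')$, that is, $\epsilon'\leq\epsilon$.

Fix indices $i\neq j$. We prove the claim in three steps.

\smallskip\noindent\textbf{Step 1:} Let $Q\in R[T]$, of degree at most two in case (a), and let $f=x_j-Q(x_i)$. Then $\nu(f\circ\psi_v)\geq N-\epsilon$ on $B\cap\{\nu(f)\geq N'\}$.

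Through a classical point of this set, take the curve on which $x_i=T$ while $f$ and the remaining coordinates are constant. In case (a) it stays in $B^+$ for $\nu(T)\geq-1/2$. For $T\in D(a,N')$ with $a\in R$, it lies in $S(i,a)\cap S(j,Q(a))$. There $\nu(f\circ\psi_v)\geq N$ by stability, so~\eqref{eq:spread} applies.

\smallskip\noindent\textbf{Step 2:} For $c\in R$, we have $\nu((x_i-\alpha-c)\circ\psi_v)\geq N-2\epsilon-\mathfrak d$ on $S(i,\alpha+c)$.

Let $c'\in R$ and $Z=S(i,\alpha+c)\cap S(j,c')$. Step 1 for $Q(T)=P(T-c)+c'$ shows that $\nu(P(x_i-c)\circ\psi_v)\geq N-\epsilon$ on $Z$. The set $\{\nu(P)\geq N-\epsilon\}$ is a disjoint union of discs around the roots of $P$, and the one around $\alpha$ lies in $D(\alpha,N-\epsilon-\mathfrak d)$. For classical $y\in\varphi(Z)$, the polydisc $y+\{\nu(v)\geq s\}$ is connected, so $(x_i-c)\circ\chi$ maps it into this one disc. Such points $y$ are dense in $\varphi(Z)$, because $Z$ is the closure of its interior. Hence $\nu((x_i-\alpha-c)\circ\psi_v)\geq N-\epsilon-\mathfrak d$ on $Z$. Now let $c'$ vary and apply~\eqref{eq:spread} on lines parallel to the $x_j$-axis.

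\smallskip\noindent\textbf{Step 3:} Let $b=Q(\alpha)$ with $Q\in R[T]$ and $\deg Q<\deg P$. Step 1 for $Q(T-c)$ and Step 2 give $\nu((x_j-b)\circ\psi_v)\geq N-2\epsilon-\mathfrak d$ on $S(i,\alpha+c)\cap S(j,b)$, for all $c\in R$. Applying~\eqref{eq:spread} on lines parallel to the $x_i$-axis, with $T=x_i-\alpha$, proves the claim.

\smallskip
Choose $m$ so large that the losses $3\epsilon$ attached to $A_m,A_{m+1},\dots$ add up to less than $1$. There are only finitely many sets $S(j,b)$ with $b\in A_m$, and they are compact. So $A_m$ is $(N_0+2)$-stable for some $s$. By case (a), $A_\infty$ is $(N_0+1)$-stable. By case (b), $A$ is $N_0$-stable.
\end{proof}

For $s\geq s_*$ we define the modulus of continuity
\[
\cN(s)=\inf_{a\in A^n}\ \liminf_{y\to\varphi(a)}\ \inf_{\nu(v)\geq s}\ \nu\bigl(x(\chi(y+v))-a\bigr),
\]
where $y$ runs through the classical points of shrinking neighborhoods of $\varphi(a)$. The innermost infimum is an infimum of functions of the form $\omega_0(s)$, taken over the coordinates $x_j$ and the lines through $y$. Hence $\cN$ is concave and nondecreasing. The good point $a=0$ shows that $\cN$ is finite, and Proposition~\ref{pr:uniform} shows that it is unbounded.

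By continuity, $\nu(x(\psi_v(a))-a)\geq\cN(s)$ for $a\in A^n$ and $\nu(v)\geq s$. The residue field of $A$ is infinite, so Lemma~\ref{lm:min} gives
\begin{equation}\label{eq:hyperplane}
\nu((x_j-b)\circ\psi_v)\geq\cN(s)\quad\text{on }B\cap\{x_j=b\},\qquad\text{for }b\in A\text{ and }\nu(v)\geq s.
\end{equation}
In the same way, $\psi_v(B)\subset B$ when $\cN(s)\geq0$. The function $\cN$ is unchanged by the action of $\mathrm{GL}_n(\ZZ)\ltimes A^n$ on the coordinates.

\subsection{The curve \texorpdfstring{$x_2=x_1^p$}{x2 = x1\^{}p}}

\begin{prop}\label{pr:slope}
All slopes of $\cN$ are at least $1$.
\end{prop}

\begin{proof}
Assume that the slopes are eventually at most $\kappa_0<1$. Put $m=12p+1$ and $M=(p+3)m+10$, and let $\delta>0$ be small. The constants in $O(\delta)$ will depend only on $p$.

If the slope of $\cN$ dropped by a factor $1+\delta$ on every distant interval of length $M+1$, then $\cN$ would be bounded. So there are an arbitrarily large $s_1$ and a $\kappa\in(0,\kappa_0]$ such that all slopes of $\cN$ on $[s_1-1,s_1+M]$ lie in $[\kappa,(1+\delta)\kappa]$. Then
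\begin{equation}\label{eq:window}
\cN(s_1+r)\geq\cN(s_1)+\kappa(r-\delta)\qquad\text{for }-1\leq r\leq M.
\end{equation}
On $X$ we use the rescaled valuation $\nu'=(\nu-\cN(s_1))/\kappa$. Fix $\delta_1\in(\delta,2\delta)\cap\nu'(A)$.

\smallskip\noindent\textbf{Step 1: A ball on which the modulus is almost attained.}
By the definition of $\cN(s_1)$, there are $a\in A^n$, a vector $v_0$ with $\nu(v_0)\geq s_1$, and a point of the polydisc $\{\nu'(x-a)\geq\delta_1\}$ at which $\nu'((x_i-a_i)\circ\psi_{v_0})<\delta$ for some $i$. After renumbering, and replacing $x_2$ by $x_1+x_2$ if necessary, this holds for both $i=1$ and $i=2$. By Lemma~\ref{lm:min}, both inequalities hold on a whole residue class $O$ of this polydisc that meets $A^n$. We translate the coordinates so that $O=\{\nu'(x)>\delta_1\}$. Then
\begin{equation}\label{eq:extremal}
\nu'((x_i-b)\circ\psi_{v_0})<\delta\quad\text{on }O,\qquad\text{for }i=1,2\text{ and all }b\in A\text{ with }\nu'(b)>\delta_1 .
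\end{equation}

\smallskip\noindent\textbf{Step 2: The lines of direction $v_0$.}
Let $i$ and $b$ be as in~\eqref{eq:extremal}. For classical $y\in\varphi(O)$, consider the logarithmic function
\[
w(\lambda)=\nu'\bigl((x_i-b)(\chi(y-\lambda v_0))\bigr),\qquad\nu(\lambda)\geq-1.
\]
Since $w(0)>\delta>w(-1)$, it has a pole in the unit disc. Let $\mu$ be any such pole. The point $\chi(y-\mu v_0)$ lies in $B\cap\{x_i=b\}$, so~\eqref{eq:hyperplane} and~\eqref{eq:window} give $\omega_\mu(r)\geq r-\delta$ on $[-1,M]$. Moreover $\omega_\mu(0)<\delta$. By concavity, the unit disc has mass at most $1+2\delta$, and
\[
r-\delta\leq\omega_\mu(r)\leq\delta+(1+2\delta)r\qquad\text{for }0\leq r\leq M.
\]
It follows that $D(\mu,M-1)$ has mass at least $\omega_\mu(M)-\omega_\mu(M-1)\geq1-2M\delta$. The unit disc cannot contain two disjoint discs of this mass, so all its poles lie in $D(\mu,M-1)$. Therefore $w(\lambda)=\omega_\mu(\nu(\lambda-\mu))$ when $0\leq\nu(\lambda-\mu)<M-1$. For all classical $\lambda$ in the unit disc we obtain
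\begin{equation}\label{eq:similar}
\min(w(\lambda),M-1)=\min(\nu(\lambda-\mu),M-1)+O(\delta).
\end{equation}
We choose one pole $\mu(y)$ for each $y$. Lemma~\ref{lm:ax} applies on $\varphi(O)$ with $E=\{w=\infty\}$, $E'=\{w>M\}$ and $N=M-1$. So near every point of $\varphi(O)$, the function $\mu$ agrees with an analytic function up to an error of valuation at least $M-4$.

\smallskip\noindent\textbf{Step 3: Imitating the coordinates.}
Fix $b\in A$ with $\nu'(b)=m+O(\delta)$, and put $X_i=x_i/b$. Let $\mu_i$ and $\mu_i'$ be the functions of Step 2 attached to $x_i$ and to $x_i-b$. Applying~\eqref{eq:similar} to $x_i$ at $\lambda=\mu_i'$ gives $\nu(\mu_i-\mu_i')=m+O(\delta)$. Put
\[
t_i=\frac{\mu_i}{\mu_i-\mu_i'},\qquad\text{so that}\qquad t_i-1=\frac{\mu_i'}{\mu_i-\mu_i'}.
\]
By~\eqref{eq:similar} at $\lambda=0$, for $c\in\{0,1\}$ and classical $y\in\varphi(O)$ we have
\begin{equation}\label{eq:imitate}
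\min\bigl(\nu(t_i(y)-c),\,12p\bigr)=\min\bigl(\kappa^{-1}\nu(X_i(\chi y)-c),\,12p\bigr)+O(\delta).
\end{equation}
Replacing $\mu_i$ and $\mu_i'$ by their analytic approximations changes $t_2-t_1^p$ by a term of valuation at least $M-4-(p+1)m-O(\delta)>12p$. Hence
\[
h=\min\bigl(\nu(t_2-t_1^p),\,12p\bigr)
\]
is locally of the form $\min(\nu(g),12p)$ with $g$ analytic. In particular, $h$ extends continuously to $\varphi(O)$, and $h\circ\varphi$ is superharmonic on planar curves.

\smallskip\noindent\textbf{Step 4: The contradiction.}
Restrict $h\circ\varphi$ to the curve $x=(bT,bT^p,0,\dots,0)$, which lies in $O$ for $\nu(T)\geq-12\kappa$. By~\eqref{eq:imitate} and continuity, up to errors $O(\delta)$ we have
\[
h\circ\varphi\geq-12p\ \text{ on }D(0,-12\kappa),\qquad
h\circ\varphi\geq12p\ \text{ on }D(0,12\kappa),\qquad
h\circ\varphi\geq12\ \text{ on }D(1,12\kappa).
\]
The Gauss points of these three discs are the ends of a tripod with legs of equal length, centered at the Gauss point of $D(0,0)$. The value of a superharmonic function at the center is at least the average of its values at the ends. Hence $h\circ\varphi\geq4-O(\delta)$ on $D(0,0)$.

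Now take a classical $T$ with $\nu(T-1)=\kappa(2+O(\delta))$. By the binomial theorem,
\[
\kappa^{-1}\nu(T^p-1)\geq\min(2+\kappa_0^{-1},4)-O(\delta).
\]
Let $y$ be a classical point close enough to the image of $T$ in $Y$. By~\eqref{eq:imitate},
\[
\nu(t_1(y)-1)=2+O(\delta)\qquad\text{and}\qquad\nu(t_2(y)-1)\geq\min(2+\kappa_0^{-1},4)-O(\delta).
\]
Since $\nu(p)=1$ in $L$, the first relation gives $\nu(t_1(y)^p-1)=3+O(\delta)$. As $2+\kappa_0^{-1}>3$, we find that $h(y)=3+O(\delta)$. For small $\delta$, this contradicts $h(y)\geq4-O(\delta)$.
\end{proof}

\subsection{Classical points}

\begin{corollary}\label{cor:lipschitz}
The map $\varphi$ sends $X(K)$ onto $Y(L)$. Every point of $X$ has a chart $V$ and a constant $c$ such that $|\varphi(z+v)-\varphi(z)|\leq c|v|$ for all classical $z\in V$ and all $|v|\leq1/c$. The same holds for $\chi$.
\end{corollary}

\begin{proof}
By Proposition~\ref{pr:slope}, the function $\cN(s)-s$ is bounded below. This is a Lipschitz estimate for $\chi$ at the image of any good point, with a constant depending on the point. By symmetry, we have the same estimate for $\varphi$.

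Choose charts $V$ and $V'$ with $\varphi(V)\subset V'$, and an $r_0$ such that the translations with $\nu(v)>r_0-1$ act on $V$. Let $g\in\cO(V')$ have norm at most one, and let $z\in V$ be good. On a line through $z$, consider the nonnegative logarithmic function $\nu(g-g(\varphi z))\circ\varphi$. Its function $\omega_0$ is concave and $\omega_0(r)-r$ is bounded below, so all slopes of $\omega_0$ are at least $1$. Therefore
\begin{equation}\label{eq:schwarz}
\nu\bigl((g-g(\varphi z))(\varphi(z+v))\bigr)\geq\nu(v)-r_0\qquad\text{for }\nu(v)\geq r_0.
\end{equation}

The classical points of a polydisc in $V$ form a complete metric space. For each $N$, those points $z$ with $\nu((g-b)(\varphi z))>N$ for some $b\in L$ form an open subset. This subset is dense, because the image under $\varphi$ of every open polydisc contains a classical point. Baire's theorem, applied to the coordinates $g$ of $V'$, shows that good points are dense for the metric. For an arbitrary classical $z\in V$, inequality~\eqref{eq:schwarz} at nearby good points then shows that $g(\varphi z)$ is a limit of elements of $L$. So $\varphi(z)$ is classical, and~\eqref{eq:schwarz} holds at all classical points of $V$. This gives the estimate for $\varphi$, and the rest follows by symmetry.
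\end{proof}

\section{Recovering the structure sheaf}\label{sec:sheaf}

We now show that $\varphi$ preserves smooth hypersurfaces. An equation for the image is given by the time it takes to reach it along a fixed direction.

\begin{lemma}\label{lm:time}
Let $t$ be an analytic function on an open subset of $X$, and let $U$ be an open subset of a chart of $Y$. Let $v\in L^n$ and $c\geq2$. Assume that $t(\chi(y+\lambda v))$ is defined for $y\in U$ and $|\lambda|\leq c^3$, and that for all classical $y$ and $\lambda$ in this range
\[
|t(\chi y)|<|v|/c\leq|t(\chi(y+v))|\qquad\text{and}\qquad|t(\chi(y+\lambda v))|\leq c^4|v|.
\]
Then for every classical $y\in U$ there is a unique $\lambda_t(y)$ in the unit disc with $t(\chi(y-\lambda_t(y)v))=0$. The function $\lambda_t$ is analytic on $U$, and
\begin{equation}\label{eq:loj}
|t(\chi(y-\lambda v))|\geq c^{-1}|v|\,|\lambda-\lambda_t(y)|^2\qquad\text{for }|\lambda|\leq1.
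\end{equation}
\end{lemma}

\begin{proof}
The function $\lambda\mapsto\nu(t(\chi(y-\lambda v)))$ is logarithmic and is not constant on the unit disc. By the hypotheses, this disc has mass at most $\log c^5/\log c^3<2$. By Corollary~\ref{cor:lipschitz}, each pole has mass at least $1$. So there is exactly one pole, and~\eqref{eq:loj} follows. Lemma~\ref{lm:ax}, applied to the sets $E'=\{|t(\chi(y-\lambda v))|<\epsilon\}$ as $\epsilon\to0$, shows that $\lambda_t$ is approximable. It is analytic by Lemma~\ref{lm:hartogs}.
\end{proof}

We write $a\asymp b$ if $a=O(b)$ and $b=O(a)$.

\begin{prop}\label{pr:diff}
For every classical $z\in X$ there are an isometric isomorphism $\sigma_z\colon K\to L$ and a $\sigma_z$-semilinear bijection $D_z\colon K^n\to L^n$ such that, in charts,
\[
\varphi(z+v)=\varphi(z)+D_zv+O(|v|^2)\qquad\text{and}\qquad|D_zv|\asymp|v|.
\]
The implied constants are uniform for $z$ in a neighborhood of any point of $X$.
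\end{prop}

\begin{proof}
All constants and radii below are uniform in $z$. By Corollary~\ref{cor:lipschitz}, the map $\Phi(v)=\varphi(z+v)-\varphi(z)$ is a bi-Lipschitz bijection between two sets containing fixed balls around $0$.

Let $\xi$ be a linear form of norm one on $K^n$, viewed as a function on the polydisc around $z$. Choose $w$ of small fixed norm with $|\xi(w)|=|w|$, and put $v=\Phi(w)$. Lemma~\ref{lm:time} applies to $\xi-\beta$, for all small $\beta\in K$, on a fixed ball around $\varphi(z)$. It gives analytic functions $\lambda_\beta$ bounded by one, whose derivatives are therefore uniformly bounded. After shrinking the ball, we have
\[
|\lambda_\beta|\asymp|\xi\circ\chi-\beta|\qquad\text{and}\qquad\lambda_0-\lambda_\beta=O(|\beta|).
\]
The first relation holds because both sides are comparable to the distance to the image of $\{\xi=\beta\}$. The second follows from the first, since $\lambda_0(y)-\lambda_\beta(y)=\lambda_0(y-\lambda_\beta(y)v)$. In particular, $\lambda_0-\lambda_\beta$ varies by $O(|\beta|\epsilon)$ on a ball of radius $\epsilon$. Let $\xi^*$ be the differential of $\lambda_0$ at $\varphi(z)$. We conclude that $\xi^*\Phi(P)=\lambda_0(\varphi(z+P))+O(|P|^2)$, and that
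\begin{equation}\label{eq:parallel}
\xi^*(\Phi(P)-\Phi(Q))=O(\epsilon^2)\qquad\text{if }\xi(P)=\xi(Q)\text{ and }|P|,|Q|\leq\epsilon.
\end{equation}

Apply this to the coordinate forms $x_i$. Then $\max_i|x_i^*\Phi(P)|\asymp|\Phi(P)|$ for small $P$, so the $x_i^*$ are coordinates on $L^n$. Let $e_i$ be the standard basis of $K^n$ and put $\alpha_i(s)=x_i^*\Phi(se_i)$. By~\eqref{eq:parallel},
\begin{equation}\label{eq:diagonal}
x_i^*\Phi(P)=\alpha_i(P_i)+O(|P|^2),\qquad\text{and}\qquad|\alpha_i(s)|\asymp|s|.
\end{equation}
Next take $\xi=x_j-ax_1$ with $j\neq1$ and $|a|\leq1$, and write $\xi^*=\sum\gamma_kx_k^*$. Evaluating on the points $\Phi(se_k)$ shows that $\gamma_k=0$ for $k\neq1,j$ and that $|\gamma_j|\asymp1$. Put $\tau_j(a)=-\gamma_1/\gamma_j$. Taking $P=be_j$ and $Q=se_1+(b+as)e_j$ in~\eqref{eq:parallel}, we get
\[
\alpha_j(b+as)=\alpha_j(b)+\tau_j(a)\alpha_1(s)+O(\max(|b|,|s|)^2).
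\]
In particular, $\alpha_j(s)=\tau_j(1)\alpha_1(s)+O(|s|^2)$ and $|\tau_j(1)|\asymp1$. So $\alpha=\alpha_1$ and $\sigma=\tau_2/\tau_2(1)$ satisfy
\[
\alpha(b+as)=\alpha(b)+\sigma(a)\alpha(s)+O(\max(|b|,|s|)^2).
\]
It follows that $\sigma(a)=\lim_{s\to0}\alpha(as)/\alpha(s)$ is additive and multiplicative, with $|\sigma(a)|\asymp|a|$. Hence $\sigma$ extends to an isometric embedding $K\to L$.

For $|p|\leq|a|\leq1$, we have $\alpha(as)/\sigma(as)-\alpha(s)/\sigma(s)=O(|s|)$. By telescoping, $\alpha(s)=\gamma\sigma(s)+O(|s|^2)$ for some $\gamma$ with $|\gamma|\asymp1$. Together with~\eqref{eq:diagonal}, this gives the expansion, with $D_z$ diagonal in the coordinates $x_i^*$.

Finally, let $w'\in L^n$. For large $k$ we can write $p^kw'=\Phi(v_k)$, and then $w'=\lim D_z(p^{-k}v_k)$. The image of $D_z$ is complete, so $D_z$ and $\sigma$ are surjective.
\end{proof}

\begin{prop}\label{pr:transport}
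Let $f$ be an analytic function on an open subset of $X$. Then the function $F$ defined on classical points by $F(\varphi z)=\sigma_z(f(z))$ is analytic.
\end{prop}

\begin{proof}
Let $Z=\{t=0\}$ be a smooth hypersurface in an open subset of $X$, with $dt\neq0$, and let $y_0$ be any point of $\varphi(Z)$. Apply Proposition~\ref{pr:diff} to $\chi$. For a suitable $c$ and all small $\varpi\in L^\times$, it gives
\[
\max_j|t(\chi(y+\varpi e_j))|\geq2|\varpi|/c
\]
at the classical points $y$ of $\varphi(Z)$ near $y_0$. By density, the same holds at $y_0$. So the hypotheses of Lemma~\ref{lm:time} hold on a neighborhood $U$ of $y_0$, for some $v=\varpi e_j$. The derivative of $\lambda_t$ along $v$ is $1$. Hence $\varphi(Z)\cap U=\{\lambda_t=0\}$ is a smooth hypersurface. By symmetry, every smooth hypersurface of $Y$ is locally of the form $\varphi(Z)$.

As $n\geq2$, a smooth curve is locally contained in a smooth hypersurface. By Lemma~\ref{lm:hartogs}, it therefore suffices to show that $F$ is approximable on $\varphi(Z)\cap U$. Let $h\in\{1,f\}$ and let $\epsilon\in K^\times$ be small. Lemma~\ref{lm:time} applies to $t-\epsilon h$, with the same $U$ and $v$. Let $y=\varphi(z)$ be a classical point of $\varphi(Z)\cap U$, and put $\lambda=\lambda_{t-\epsilon h}(y)$. By~\eqref{eq:loj} for $t$, we have $|\lambda|^2=O(|\epsilon|)$. By Proposition~\ref{pr:diff}, the equation $(t-\epsilon h)(\chi(y-\lambda v))=0$ reads
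\[
\gamma_y\,\sigma_z^{-1}(\lambda)+\epsilon h(z)=O(|\lambda|^2+|\epsilon\lambda|),\qquad\text{where }\gamma_y=dt(D_z^{-1}v).
\]
If $\varpi$ was chosen small enough, then $|\gamma_y|\geq|v|/c$. Hence $\lambda=-\sigma_z(\epsilon h(z)/\gamma_y)+O(|\epsilon|^2)$, uniformly in $y$. It follows that $\lambda_{t-\epsilon}$ is invertible on $\varphi(Z)\cap U$, and that
\[
\lambda_{t-\epsilon f}/\lambda_{t-\epsilon}=F+O(|\epsilon|)
\]
there. The left-hand side is analytic, so $F$ is approximable.
\end{proof}

\begin{thm}\label{thm:harmonic}
A totally harmonic homeomorphism between connected smooth spaces of dimension $n\geq2$ satisfies condition \emph{(vi)} of Theorem~\ref{thm:main}, and the two isomorphisms are unique.
\end{thm}

\begin{proof}
The map $f\mapsto F$ of Proposition~\ref{pr:transport} is a morphism of sheaves of rings, and the same construction for $\chi$ gives its inverse. The equality $|F\circ\varphi|=|f|$ holds at classical points, hence everywhere.

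Let $a\in K$ with $|a|\leq1$, and let $F_a$ correspond to the constant function $a$. For every $k$, the function $F_a$ is the $p^k$-th power of an analytic function bounded by one. So its derivatives vanish, and it is constant. Thus $\sigma=\sigma_z$ does not depend on $z$.

If $V'$ is an affinoid domain of $Y$ that $\chi$ maps into the interior of an affinoid domain $V$, we obtain a $\sigma$-semilinear homomorphism $\cO(V)\to\cO(V')$ inducing $\chi$. These glue to a morphism $Y\to X\otimes_{K,\sigma}L$, which is an isomorphism by symmetry.

For uniqueness, consider a $\sigma$-semilinear automorphism of $X$ that fixes all points. Applying it to a coordinate on a polydisc shows that $\sigma$ is an analytic function near $0$. As $\sigma$ fixes the integers, it is the identity. Then the automorphism is the identity as well.
\end{proof}

\section{Piecewise linear structures and adic spaces}\label{sec:pl}

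We recall the dictionary between a smooth space $X$ and its adic space, from~\cite[\S8.3]{Huber} and~\cite{Temkin}. Compact analytic domains of $X$ correspond to quasi-compact open subsets of $X^{\ad}$. The space $X^{\ad}$ is recovered from this lattice, and $X$ is its largest Hausdorff quotient. So condition (v) says that $\varphi$ and $\varphi^{-1}$ preserve compact analytic domains.

Let $k$ be the residue field of $K$. The closure of $x\in X$ in $X^{\ad}$ is the Riemann--Zariski space $\RZ(\widetilde{\sH}(x))$ of valuations on $\widetilde{\sH}(x)$ that are trivial on $k$. Its dimension $d(x)$ is the transcendence degree of $\widetilde{\sH}(x)$ over $k$. Two compact analytic domains with the same trace on this closure agree near $x$. If $d(x)=n$, then $\widetilde{\sH}(x)$ is finitely generated over $k$ and $|\sH(x)|=|K|$.

The goal of this section is the following result.

\begin{prop}\label{pr:adic}
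A homeomorphism $\varphi$ between smooth spaces of dimension $n\geq2$ that satisfies condition \emph{(v)} is harmonic.
\end{prop}

We fix such a $\varphi$. Note that $d(\varphi x)=d(x)$ for all $x$.

\subsection{Residue fields}
The first lemma follows the strategy of~\cite{KLOS} and~\cite{CO}: we recover pencils from the topology, and then the field from the pencils. It relies on two results. By~\cite[Theorem~1.1]{BPS}, given infinitely many disjoint prime divisors on a normal projective variety over an algebraically closed field, there is a morphism onto a smooth curve, with connected fibers, such that all but finitely many of the divisors are fibers. By~\cite[Theorem~4.15]{Poizat}, an infinite field whose underlying set and operations are constructible over an algebraically closed field $k$ is constructibly isomorphic to $k$.

\begin{lemma}\label{lm:rz}
Let $F/k$ and $F'/k'$ be function fields of transcendence degree at least two over algebraically closed fields of characteristic $p$. Every homeomorphism $h\colon\RZ(F)\to\RZ(F')$ is induced by an isomorphism $\theta\colon F'^{\perf}\to F^{\perf}$ of perfect closures with $\theta(k')=k$.
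\end{lemma}

\begin{proof}
All models below are normal and projective. Let $P'$ be a model of $F'$, covered by finitely many affine open sets. Their preimages in $\RZ(F)$ are quasi-compact and open, so they come from a model $P$ of $F$. The fiber of $\RZ(F)\to P$ over a closed point is closed, and it is connected by Zariski's connectedness theorem. Its image in $P'$ is closed, connected and contained in an affine open set, so it is a point. Thus $h$ descends to a continuous surjection $P(k)\to P'(k')$. The same argument for $h^{-1}$ shows that this map is a homeomorphism over a dense open subset of $P'$.

Call a nonconstant $g\in F'$ \emph{primitive} if $k'(g)$ is algebraically closed in $F'$. By Bertini's theorem, the quotient of two general linear forms on a model is primitive. Given a primitive $g$, choose $P'$ on which $g$ is a morphism. The fibers $Z_b$ of $P(k)\to\pr^1(k')$ are closed, connected and disjoint, and all but finitely many of them contain a divisor. Let $\pi_g\colon P\to C_g$ be the fibration that~\cite{BPS} attaches to these divisors. Each $Z_b$ is disjoint from some fiber of $\pi_g$, so it lies in a single fiber. Each fiber of $\pi_g$ is then a finite disjoint union of sets $Z_b$, and so it equals one of them. We obtain a bijection $\beta_g\colon\pr^1(k')\to C_g(k)$.

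If $g_1$ and $g_2$ are primitive and algebraically independent, then the graph of $\beta_{g_2}\beta_{g_1}^{-1}$ is the image of the closed set $\{g_1=g_2\}\subset P(k)$, so it is constructible. Passing through a third element, we get the same for any two primitive elements. Now choose $g_1$ and $g_2$ independent and such that $g_1$, $g_2$, $g_1+g_2$ and $g_1/g_2$ are primitive. The images of $P$ in the corresponding triple products of curves show that $\beta_{g_1}$ carries the operations of $k'$ to constructible ones. By~\cite{Poizat}, there is an isomorphism $\sigma\colon k'\to k$ such that $\sigma\beta_g^{-1}$ is constructible for every primitive $g$. Outside a finite set, this map is given by an element $\theta(g)\in k(C_g)^{\perf}$. Hence
\begin{equation}\label{eq:values}
\theta(g)(v)=\sigma\bigl(g(hv)\bigr)
\end{equation}
for all closed points $v\in\RZ(F)$ with $hv$ centered in some dense open set. Primitive elements generate $F'$, and~\eqref{eq:values} respects polynomial relations. So $\theta$ extends to an embedding $F'^{\perf}\to F^{\perf}$.

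On any model $P'$ there is a dense affine open set $U'$ over which~\eqref{eq:values} holds for all regular functions. Let $g$ be a quotient of general linear forms. Every member of its pencil meets $U'$ outside the base locus, and both sides of~\eqref{eq:values} are constant on the fibers of $\pi_g$. So for this $g$, the identity~\eqref{eq:values} holds at all closed points $v$. Such functions $g$ separate any two points of $P'$, and therefore $hv=v\circ\theta$ for closed $v$. Closed points are dense for the constructible topology, so this holds for all $v$. Finally, $F^{\perf}$ is a finite separable extension of $\theta(F'^{\perf})$ to which every valuation extends uniquely, so $\theta$ is surjective.
\end{proof}

Let $d(x)=n$ and $y=\varphi(x)$. Lemma~\ref{lm:rz} provides an isomorphism $\theta_x\colon\widetilde{\sH}(y)^{\perf}\to\widetilde{\sH}(x)^{\perf}$. For a unit $g$ near $y$, let $\tilde g$ be the reduction of a scalar multiple of $g$ with norm one at $y$. Let $f$ be a unit near $x$, with $|f(x)|=1$, whose reduction is $\theta_x(\tilde g)^{p^j}$ for some $j$. Comparing traces on the closure of $x$, we see that
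\begin{equation}\label{eq:sign}
\nu(g)\circ\varphi-\nu(g(y))\ \text{ and }\ \nu(f)\ \text{ have the same sign on a neighborhood of }x.
\end{equation}

\subsection{Generic curves}
Given functions $t=(t_2,\dots,t_n)$ on an open subset of a smooth space, let $\Gamma_t$ be the fiber of $t$ over the Gauss point $\eta$ of the unit polydisc. It is a curve without boundary over $\sH(\eta)$, and it is smooth because the characteristic is zero. Its points satisfy $d\geq n-1$, and every point with $d\geq n-1$ lies on such a curve.

\begin{lemma}\label{lm:germs}
Let $d(x)=n-1$, $x\in\Gamma_t$ and $\varphi(x)\in\Gamma_{t'}$. Then $\varphi$ identifies the germs of $\Gamma_t$ and $\Gamma_{t'}$ at these points.
\end{lemma}

\begin{proof}
Choose affinoid domains $V\ni x$ and $V'\supset\varphi(V)$ on which $|t|\leq1$ and $|t'|\leq1$. We claim that $\varphi$ maps each fiber of the reduction map $\red_V$ into a fiber of $\red_{V'}$. The fibers over closed points are the connected components of the interior~\cite{Bosch}, so the claim holds for them. Now take a Zariski open subset of the reduction of $V'$. Its preimage in $V^{\ad}$ is constructible, as is the complement of this preimage. So both have constructible images in the reduction of $V$. These images share no closed point, because every nonempty constructible subset of $V^{\ad}$ contains a classical point. Hence they are disjoint, and the claim follows.

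The point $\red_V(x)$ is closed in the generic fiber of $\tilde t$. Also, $x$ is not a boundary point of the affinoid curve $\Gamma_t\cap V$, since those points satisfy $d=n$. So the fiber of $\red_V$ through $x$ is a neighborhood of $x$ in $\Gamma_t$. The fiber of $\red_{V'}$ through $\varphi(x)$ lies in $\Gamma_{t'}$. This gives one inclusion of germs, and the other follows by symmetry.
\end{proof}

\begin{lemma}\label{lm:extremum}
Let $u=\nu(g)\circ\varphi$, where $g$ is a unit. If the restriction of $u$ to a curve $\Gamma_t$ has a local extremum at $x$, then this restriction is constant near $x$. Moreover, $u$ is constant on every open polydisc in its domain.
\end{lemma}

\begin{proof}
The valuation of a unit on a curve without boundary has the first property, by the maximum principle~\cite{GR}. We reduce to this case by~\eqref{eq:sign} if $d(x)=n$, and by Lemma~\ref{lm:germs} if $d(x)=n-1$.

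In an open polydisc, take $t_i=(x_i-c_i)/\varpi$, so that $\Gamma_t$ is an open disc. A relatively compact open subdisc $\Delta$ has a single boundary point. If $u$ were not constant on $\Delta$, one of its extreme values would be attained on a compact open subset of $\Delta$, which is impossible. So $u$ is constant on $\Gamma_t$. Letting $\varpi\to0$, we find that $u$ is constant on lines parallel to the $x_1$-axis. The same holds for the other axes.
\end{proof}

\subsection{Affine structures}
Let $\trop=(\nu(x_1),\dots,\nu(x_n))$ be the tropicalization map of the torus $(\GG_m^n)^{\an}$. For $q\in\RR^n$, let $x_q$ be the point of the standard skeleton over $q$. We call $q$ \emph{rational} if its coordinates lie in $\nu(K^\times)$. A line is \emph{rational} if it has rational direction and contains a rational point.

\begin{lemma}\label{lm:affine}
Let $W\subset\RR^n$ be open and convex, and suppose that $T=\trop^{-1}(W)$ is an open subspace of $X$. Assume that there are units $g_1,\dots,g_n$ on $\varphi(T)$ such that no nontrivial monomial in them has constant absolute value. Then for every unit $g$ on $\varphi(T)$ there is an affine function $u_g$ on $W$ with $\nu(g)\circ\varphi=u_g\circ\trop$.
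\end{lemma}

\begin{proof}
For rational $q$, the residue classes of $\trop^{-1}(q)$ are open polydiscs with $x_q$ in their closure. By Lemma~\ref{lm:extremum} and density, $\nu(g)\circ\varphi=u_g\circ\trop$ for a continuous function $u_g$. It follows that $\theta_{x_q}(\tilde g)$ is a unit on the perfection of the reduced torus. So it is a monomial, with exponent $m_q(g)\in\ZZ[1/p]^n$. By~\eqref{eq:sign},
\begin{equation}\label{eq:sign2}
u_g(q+w)-u_g(q)\ \text{ and }\ m_q(g)\cdot w\ \text{ have the same sign for small }w.
\end{equation}

A rational line in $W$ is the image of an annulus of the form $\Gamma_t$. On such a line, $u_g$ is constant near each of its local extrema, by Lemma~\ref{lm:extremum}. Hence it is either constant or strictly monotone on the line. In particular, if $m_q(g)=0$ for one rational $q$, then $u_g$ is constant on $W$. By our hypothesis, the matrix $M_q$ with rows $m_q(g_i)$ is therefore invertible for all rational $q$.

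Put $\Psi=(u_{g_1},\dots,u_{g_n})$. By continuity, $a\cdot\Psi$ is monotone on every segment, for every $a\in\ZZ^n$. So $\Psi$ maps each segment $[q,q']$ onto $[\Psi(q),\Psi(q')]$. If $\Psi(q)=\Psi(q')$ with $q\neq q'$, then $\Psi$ would map an $n$-simplex with $q$ and $q'$ among its vertices into a hyperplane. This is impossible: by~\eqref{eq:sign2}, near a rational point $q''$ the map $\Psi-\Psi(q'')$ takes values in all open orthants. Thus $\Psi$ is injective. An injective map from an open convex subset of $\RR^n$ to $\RR^n$ that preserves segments is fractional linear when $n\geq2$~\cite[Theorem~2.17]{AFM}. So, at a fixed rational point $q_0$, we can write
\[
\Psi(q_0+w)=\Psi(q_0)+\frac{Sw}{1+c(w)},
\]
with $S$ an invertible matrix and $c$ a linear form. Applying~\eqref{eq:sign2} to the monomials in the $g_i$, we see that $M_q$ is proportional to the differential of $\Psi$ at $q$.

The reductions $\tilde g_i$ are algebraically independent at $\varphi(x_{q_0})$, so the morphism $(g_1,\dots,g_n)$ is finite near this point, say of degree $d_0$. For rational $q$ near $q_0$, the prime-to-$p$ part of $\det M_q$ is the separable degree of $\widetilde{\sH}(\varphi x_q)$ over the subfield generated by the $\tilde g_i$ and the constants. It is therefore at most $d_0$. Hence $M_q\in\mathrm{GL}_n(\ZZ_{(\ell)})$ for a fixed prime $\ell>\max(d_0,p)$.

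For $q=q_0+w$, the matrix $M_{q_0}^{-1}M_q$ is proportional to $(1+c(w))I-w\otimes c$, whose eigenvalues are $1$ and $1+c(w)$. So $c(w)$ is integral over $\ZZ_{(\ell)}$ for all small rational $w$. Replacing $w$ by $w/\ell^j$ for large $j$ gives $c=0$, so $\Psi$ is affine. For an arbitrary unit $g$, some positive power of $g$ has the same exponent at $q_0$ as a monomial in the $g_i$. Their quotient has constant absolute value, so $u_g$ is affine as well.
\end{proof}

A neighborhood of $x_q$ contains all points at which finitely many given Laurent polynomials have nearly the same absolute values as at $x_q$. Remove their tropical hypersurfaces from a small ball around $q$, and call the components of what remains \emph{sectors} at $q$. Sectors are convex, and the neighborhood contains $\trop^{-1}(W)$ for every sector $W$.

\begin{proof}[Proof of Proposition~\ref{pr:adic}]
The question is local along a planar curve. So we may assume that $X=\Omega\times D$, where $\Omega$ is open in the $x_1$-line and $D$ is an open polydisc of radius greater than one, and that $g$ is a unit on $Y$. By Lemma~\ref{lm:extremum}, the function $u=\nu(g)\circ\varphi$ comes from $\Omega$ and is constant on all open discs in $\Omega$. It remains to prove that $u$ is harmonic at each point $a\in\Omega$ of type 2 or 3.

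\smallskip\noindent\textbf{Case 1:} Assume that $a$ has type 2. We may suppose that it is the Gauss point. Let $x$ be the Gauss point of the unit polydisc, and normalize $g$ so that $u(x)=0$. The function $u$ vanishes over all but finitely many residue classes of $x_1$, so $f=\theta_x(\tilde g)$ lies in $k(x_1)^{\perf}$. Let $\Sigma\subset\pr^1(k)$ be a finite set that contains the exceptional classes and the zeros and poles of $f$. For $P\in\Sigma$, let $x_P$ be a coordinate of the form $x_1-b$ or $1/x_1$ whose reduction vanishes at $P$. For a suitable power $Q$ of $p$, there are units $g_P,g_2,\dots,g_n$ near $\varphi(x)$, of norm one at this point, whose reductions correspond under $\theta_x$ to those of $x_P^Q,x_2^Q,\dots,x_n^Q$.

We work in the torus with coordinates $(x_P,x_2,\dots,x_n)$. Let $\Psi(q)$ be the vector of valuations of $g_P,g_2,\dots,g_n$ at $\varphi(x_q)$. By~\eqref{eq:sign}, for each $b\in\ZZ^n$ the numbers $b\cdot\Psi(q)$ and $b\cdot q$ have the same sign for small $q$. So Lemma~\ref{lm:affine} applies to the sectors at $0$, and $\Psi$ is linear on each of them. The signs force $\Psi(q)=cq$ with $c>0$. By continuity, $c$ is the same on all sectors. It does not depend on $P$, because the ray spanned by $e_2$ gives the same points of $X$ for all $P$.

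Write $\ord_Pf=j/i$ with integers $j$ and $i>0$. The reduction of $g^{iQ}g_P^{-j}$ corresponds to a function of $x_1$ with neither a zero nor a pole at $P$. By~\eqref{eq:sign}, its valuation vanishes at $\varphi(x_{re_1})$ for small $r>0$. So $u$ is affine on an initial segment in the direction $P$, with slope $(c/Q)\ord_Pf$. These slopes add up to zero.

\smallskip\noindent\textbf{Case 2:} Assume that $a$ has type 3. After a translation, the point $x=x_{q_0}$ lies over $a$, where $q_0=(r_0,0,\dots,0)$ and $r_0\notin\nu(K^\times)$. Here $d(x)=n-1$. Put $y=\varphi(x)$ and $q(\epsilon)=q_0+(0,\epsilon,\epsilon^2,\dots,\epsilon^{n-1})$. As $\epsilon\to0^+$, the points $x_{q(\epsilon)}$ converge in the constructible topology of $X^{\ad}$ to a valuation of rank $n-1$ on $\widetilde{\sH}(x)$. Its image in $Y^{\ad}$ is a valuation $\xi$ of rank $n-1$ on $\widetilde{\sH}(y)$. Choose units $t=(t_2,\dots,t_n)$ near $y$, of norm one at $y$, whose reductions have linearly independent values under $\xi$.

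By Lemma~\ref{lm:germs}, the germ of the smooth curve $\Gamma_t$ at $y$ is homeomorphic to the germ of an annulus at a point of its skeleton. So $y$ is not of type 1 or 4 on $\Gamma_t$. It is not of type 2 either, since $d(y)=n-1$. Thus it has type 3, and there is a unit $t_1$ near $y$ with $\nu(t_1(y))\notin\nu(L^\times)$.

Take a neighborhood of $x$ on whose image all $t_i$ are units. Let $W$ be the corresponding sector at $q_0$ that contains $q(\epsilon)$ for small $\epsilon$. Since $r_0\notin\nu(K^\times)$, the closure of $W$ contains a segment of direction $e_1$ around $q_0$. We check the hypothesis of Lemma~\ref{lm:affine} for $t_1,\dots,t_n$. A monomial that involves $t_1$ has valuation outside $\nu(L^\times)$ at $y$, and inside $\nu(L^\times)$ at $\varphi(x_q)$ for rational $q$. A nontrivial monomial in $t_2,\dots,t_n$ has norm one at $y$ but not at $\xi$, hence not at $\varphi(x_{q(\epsilon)})$ for small $\epsilon$. In both cases its absolute value is not constant over $W$. So $u$ is affine on $W$, and hence on the segment through $a$.
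\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition (vi) clearly implies all the others. Each of (i)--(iii) implies that $\varphi$ is totally harmonic. So does (v), by Proposition~\ref{pr:adic} applied to $\varphi$, to its inverse, and to the conjugates of local analytic isomorphisms. In these four cases, Theorem~\ref{thm:harmonic} gives (vi) and the uniqueness.

It remains to see that (iv) implies (v). The zero set of a piecewise linear function is locally a finite union of affinoid domains. Conversely, a compact analytic domain is locally a finite union of rational domains, by the Gerritzen--Grauert theorem. The rational domain $\{|f_i|\leq|g|\text{ for all }i\}$ is the zero set of the nonnegative piecewise linear function
\[
\log\max_i(|f_i|,|g|)-\log\max_i(|pf_i|,|g|),
\]
and a finite union of such domains is the zero set of a minimum of such functions. Hence $\varphi$ and $\varphi^{-1}$ preserve compact analytic domains.
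\end{proof}

\section{The Grassmannian of planes and the Petersen graph}\label{sec:examples}

In this section we specialize to proper varieties, where analytic isomorphisms are algebraic by GAGA~\cite[\S3.4]{Berk}.

\begin{proof}[Proof of Corollary~\ref{cor:galois}]
The isometric automorphisms of $\CC_p$ are the continuous extensions of the elements of $\Gal(\overline{\QQ}_p/\QQ_p)$. By Theorem~\ref{thm:main} and GAGA, the homeomorphisms of $Z_{\CC_p}^{\ad}$ correspond bijectively to the automorphisms of the scheme $Z_{\CC_p}$ that are semilinear over one of these. The model over $\QQ_p$ splits the resulting extension.
\end{proof}

\begin{example}
For $n\geq5$, the automorphism group of $\Gr(2,n)$ is $\mathrm{PGL}_n$~\cite{Chow}. So the piecewise linear homeomorphisms of $\Gr(2,n)^{\an}$ over $\CC_p$ form the group $\mathrm{PGL}_n(\CC_p)\rtimes\Gal(\overline{\QQ}_p/\QQ_p)$.

The torus quotient of $\Gr(2,5)$ considered in~\cite[\S7]{CHW} is compactified by the quintic del Pezzo surface $\overline{M}_{0,5}$. Its boundary complex is the Petersen graph. Its automorphisms are all defined over $\QQ$ and form the symmetry group $S_5$ of this graph. Hence
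\[
\Homeo\bigl(\overline{M}_{0,5,\CC_p}^{\,\ad}\bigr)=S_5\times\Gal(\overline{\QQ}_p/\QQ_p).
\]
\end{example}

\begin{example}\label{ex:sharp}
Theorem~\ref{thm:main} fails for curves. On the analytic projective line, the map that is $T\mapsto T+p$ on $\{|T|<1\}$ and the identity elsewhere satisfies (i)--(v), but not (vi).

It also fails over fields of characteristic $p$. If $|a_j|<1$ and $a_j\to0$, then
\[
(x_1,x_2)\longmapsto\Bigl(x_1,\ x_2+\sum_{j\geq1}a_jx_1^{1/p^j}\Bigr)
\]
is an automorphism of the completed perfection of the open bidisc, and hence a homeomorphism of the adic bidisc. When infinitely many $a_j$ are nonzero, it maps the line $x_2=0$ to a set that is not an analytic curve.

Finally, the theorem does not extend to perfectoid spaces. By Scholze's tilting equivalence~\cite{Scholze}, every perfectoid space over $\CC_p$ is homeomorphic to one of characteristic $p$.
\end{example}

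\end{document}
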